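# Ergodicity of two-component KPZ equations at arbitrary coupling

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study two coupled KPZ equations on the circle, in a regime where no invariant measure is known explicitly. We assume that the underlying system of conservation laws is hyperbolic and that its flux vanishes only at the origin. We show that the slope comes down from infinity, has a unique invariant measure, and mixes exponentially fast, uniformly over initial conditions. The noise, the nonlinearity and the length of the circle may all be arbitrarily large.

## 1 Introduction

This article concerns the long time behaviour of the system
$$\partial_t u=\partial_x^2u+\partial_x\Gamma(u,u)+\sigma\,\partial_x\xi ,\tag{1.1}$$
where $u:\mathbf R_+\times\mathbf T\to\mathbf R^2$ has mean zero, $\Gamma:\mathbf R^2\times\mathbf R^2\to\mathbf R^2$ is symmetric and bilinear, $\sigma$ is a matrix, and $\xi$ is an $\mathbf R^2$-valued space-time white noise. It describes the slope of the solution to two coupled KPZ equations.

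Such systems were introduced by Ertaş and Kardar [EK92] and are the basic equations of nonlinear fluctuating hydrodynamics [Spo14]. Their universality classes are defined through the steady state, see [RDKKS24, RDKS25]. Our motivation is that, outside special cases, the existence of this steady state has remained open. We work under the following assumption.

**Assumption 1.1.** The matrix $\sigma$ is invertible, and

- (H1) for every $u$, the matrix $\Gamma(u,\cdot)$ is diagonalisable over $\mathbf R$;
- (H2) $\Gamma(u,u)\neq0$ for every $u\ne0$.

For example, the Ertaş–Kardar flux $\Gamma(u,u)=(\lambda_1u_1^2+\lambda_2u_2^2,\,2\lambda_3u_1u_2)$ is covered whenever $\lambda_2\lambda_3>0$ and $\lambda_1\neq0$.

We first recall what is known. Local solutions were constructed by Funaki and Hoshino [FH17], building on [GP17], see also [KM17]. Under the *trilinear condition*, which asks that $\sigma^{-1}\Gamma(\sigma\cdot,\sigma\cdot)$ be a totally symmetric tensor, white noise is invariant. Global existence and ergodicity then follow [FH17, HM18, GP20]. An invariant measure also exists when a linear change of variables decouples the nonlinearity [FH17, FFSV25]. Both conditions have positive codimension. In the example above with diagonal $\sigma$, they read $\lambda_2\sigma_2^2=\lambda_3\sigma_1^2$ and $\lambda_1=\lambda_3$ respectively. The recent global estimates of [Ji26, SS26] are for scalar equations.

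For systems there is no maximum principle, and one has to use the energy, which is infinite for solutions to (1.1). Hairer and Zhao [HZ24], improving on [HR24], met the same difficulty for the 2D Navier–Stokes equations. They split the noise at a frequency determined by the current size of the solution, leave its low modes in the energy estimate, where Itô's formula handles them, and iterate over stopping times. This yields an invariant measure when the noise is weak at high frequencies. Their idea is the starting point of our work.

Two further ingredients are needed. First, our noise is half a derivative rougher, so the large part of the solution cannot be treated as a perturbation at the frequency where we split. We therefore let it transport the high modes of the noise. Stochastic objects adapted to a large background were used in a different setting in [BC24].

Second, the noise feeds energy into the system at a rate that viscosity alone does not compensate unless $\sigma$ is small. We show that the nonlinearity steepens every large profile, which forces dissipation at a superlinear rate. The proof is a quantitative form of compensated compactness [Tar79, DiP83, Ser00]. That method was applied to the decay of periodic solutions in [CF99] and to some quadratic fluxes in [CK95]. For scalar equations, coercivity of the Burgers term is exploited in [GJO15, Ji26]. Combining short time control with deterministic decay is also the strategy of [BCHZ26].

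### 1.1 Main results

Let $\mathcal X$ be the space of mean zero elements of $\mathcal C^{-3/4}(\mathbf T;\mathbf R^2)$. Solutions to (1.1) are those of [FH17], recalled in Proposition 2.2.

**Theorem 1.2.** *Under Assumption 1.1, the solution to (1.1) is global for every $u_0\in\mathcal X$. There is $N>0$ such that, for every $p\ge1$ and $t>0$,*
$$\sup_{u_0\in\mathcal X}\mathbf E\sup_{t\le t'\le t+1}\|u(t')\|_{\mathcal C^{-3/4}}^p\le C_p\,(1\wedge t)^{-Np}.\tag{1.2}$$

Write $\mathcal P_t$ for the transition kernels of the resulting Markov process.

**Theorem 1.3.** *Under Assumption 1.1, equation (1.1) has exactly one invariant probability measure $\mu_\star$ on $\mathcal X$. It has moments of all orders, and there are $C,\gamma>0$ such that*
$$\sup_{u_0\in\mathcal X}\|\mathcal P_t(u_0,\cdot)-\mu_\star\|_{TV}\le Ce^{-\gamma t}.$$

**Remark 1.4.** Working on a circle of length $L$ amounts to replacing $\sigma$ by $\sqrt L\sigma$, so both results hold for every $L$. The exponent $N$ comes from an argument by contradiction and is not explicit.

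**Remark 1.5.** The dissipation mechanism requires both (H2) and the restriction to two components. If $\Gamma(e,e)=0$, the noiseless equation reduces to the heat equation on multiples of $e$. For the three-component flux $(|u|^2,2u_1u_2,2u_1u_3)$, which satisfies (H1) and (H2), every multiple of $e^{-4\pi^2t}(0,\cos2\pi x,\sin2\pi x)$ solves the noiseless equation. We make no claim about these cases, nor about unequal viscosities.

### 1.2 Notations

We write $\mathbf T=\mathbf R/\mathbf Z$, $\partial=\partial_x$, $D=-i\partial$, $\mathcal L=\partial_t-\partial^2$, $\|\cdot\|=\|\cdot\|_{L^2}$ and $\mathcal C^a=B^a_{\infty,\infty}$. In $L^pE$, the first norm is in time.

The Littlewood–Paley blocks $\Delta_j$ are those of [BCD11], and $\mu$ always stands for $2^j$. With $S_j=\sum_{i\le j-2}\Delta_i$ and $\tilde\Delta_j=\sum_{|i-j|\le1}\Delta_i$, we set
$$f\prec g=\sum_j\Gamma(S_jf,\Delta_jg),\qquad f\odot g=\sum_j\Gamma(\tilde\Delta_jf,\Delta_jg).$$
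The one-sided maximal function is $\mathcal Mf(t)=\sup_{h>0}h^{-1}\int_{t-h}^t|f|$.

**Organisation of the article.** Section 2 explains the strategy and states the two main bounds. Section 3 proves the stochastic one and deduces Theorem 1.2. Section 4 proves the deterministic one. Section 5 proves Theorem 1.3.

## 2 Preliminaries and strategies

### 2.1 Preliminaries

We use the following normal form of Schaeffer and Shearer [SS87] throughout.

**Lemma 2.1.** *After a linear change of variables, $\Gamma(u,u)=\nabla\mathsf C(u)$ with*
$$\mathsf C(u)=\tfrac\alpha3u_1^3+\beta u_1^2u_2+u_1u_2^2,\qquad\beta\ge0.\tag{2.1}$$

*Proof.* By (H1), $-\det$ is positive definite on the space of traceless parts of the matrices $\Gamma(u,\cdot)$. This form has signature $(2,1)$ on traceless matrices, so that space is orthogonal to some traceless $K$ with $\det K=1$. In coordinates where $K$ is a rotation, every $\Gamma(u,\cdot)$ is symmetric. Hence $\Gamma(u,u)$ is the gradient of a cubic form.

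Rotate so that this form vanishes at $(0,1)$. The coefficient of $u_1u_2^2$ is then non-zero by (H2). A dilation and a reflection give (2.1). ∎

In particular $\int v\cdot\partial\Gamma(v,v)=0$. Fix an even, compactly supported mollifier $\varrho$ and set $\xi_\varepsilon=\sigma\varrho_\varepsilon*\xi$. The equation
$$\mathcal Lu=\partial\big(\Gamma(u,u)+\xi_\varepsilon\big)\tag{2.2}$$
has global solutions, smooth in space for $t>0$, by the usual $L^2$ estimate. Let $X,Y,Z$ be the stationary mean zero solutions to
$$\mathcal LX=\partial\xi_\varepsilon,\qquad\mathcal LY=\partial\Gamma(X,X),\qquad\mathcal LZ=2\partial\Gamma(X,Y).$$
The following is taken from [FH17, Theorems 1.1 and 2.1, Sections 3 and 5].

**Proposition 2.2.** *Let $\kappa>0$ be small.*

*(a) There are constants $c_\varepsilon$ such that, with $Q=\Gamma(Y,Y)+2X\odot Z-c_\varepsilon$, the supremum over any bounded time interval of*
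$$\|X\|_{\mathcal C^{-1/2-\kappa}}+\|Y\|_{\mathcal C^{-\kappa}}+\|Z\|_{\mathcal C^{1/2-\kappa}}+\|Q\|_{\mathcal C^{-\kappa}}$$
*has all moments bounded uniformly in $\varepsilon$. These objects belong to an enhanced noise $\mathbf X_\varepsilon$, which converges in every $L^p(\Omega)$ to a limit $\mathbf X$.*

*(b) There is a map $\mathcal S(u_0,\mathbf X,k)$, with $k\in C_t\mathcal C^{-\kappa}$, such that $\mathcal S(u_0,\mathbf X_\varepsilon,k)$ solves (2.2) with the additional forcing $\partial k$. It is defined up to a lower semicontinuous explosion time, at which the $\mathcal C^{-3/4}$ norm diverges, and it is continuous before that time. The solution to (1.1) is $\mathcal S(u_0,\mathbf X,0)$.*

*(c) For $k=0$, and for a time bounded below by a negative power of $2+\|u_0\|_{\mathcal C^{-3/4}}+\|\mathbf X\|$, the norm $\|(u-X-Y)(t)\|_{\mathcal C^{1/3}}$ is bounded by a polynomial in this quantity and $1/t$.*

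The forcing $k$ does not appear in [FH17]. However, their enhanced noise has a free component in $C_t\mathcal C^{-\kappa}$, standing for $Y\otimes Y$, which enters the equation only additively, through $\Gamma$. Since $\Gamma:\mathbf R^2\otimes\mathbf R^2\to\mathbf R^2$ is onto, $k$ can be absorbed into that component.

We also use three standard facts [BCD11].

- Multiplication maps $\mathcal C^{1/10}\times\mathcal C^{-\kappa}$ to $\mathcal C^{-\kappa}$.
- If $F_j$ has frequencies of order $\mu$ and $\|F_j\|_\infty\le\mu^\kappa$, then $\|\sum_jF_j\|_{\mathcal C^{-\kappa}}\lesssim1$.
- A convolution operator with kernel $K$ satisfies
$$\|K*(fg)-f\,K*g\|_{L^p}\le\|xK\|_{L^1}\|\partial f\|_{L^p}\|g\|_\infty.\tag{2.3}$$

### 2.2 Itô's formula and shock formation

From now on $u$ solves (2.2) with an arbitrary $\mathcal F_0$-measurable initial condition, all constants are uniform in $\varepsilon$, and
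$$b=u-X-Y.$$

Suppose that $\|b\|\approx\lambda$ is large. As in [HZ24], we leave the low modes of the noise in the energy estimate. We cut at frequency $\lambda^{1/2}$, so that the Itô correction is of order $\lambda^{3/2}$. Treating the other modes carefully, we shall find that the noise injects energy at a rate of at most $\lambda^{2+\kappa}$, for any $\kappa>0$.

Poincaré's inequality only guarantees dissipation at rate $\lambda^2$. The following deterministic result, proved in Section 4, improves on this by a power.

**Proposition 2.3.** *There are $\delta_0\in(0,1)$ and $\lambda_0$ with the following property. Let $\lambda\ge\lambda_0$, let $I$ be an interval of length $\lambda^{-\delta_0}$, and let $v\in C(I;L^2)$ have mean zero and satisfy*
$$\partial_tv=\partial\big(\Gamma(v,v)+G\big),\qquad\|\partial v\|_{L^2(I;L^2)}\le3\lambda,\qquad\|G\|_{L^2(I;L^2)}\le\lambda^{3/2}.$$
*Then $\min_I\|v\|\le\lambda/4$.*

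Together with the energy estimate, it leads to our main bound.

**Proposition 2.4.** *There is $R>1$ such that the following holds for all $\delta\in(0,1)$ and $p\ge1$. For every $\lambda\ge1$ and every stopping time $s\in(0,2]$, outside an event of probability $C_{\delta,p}\lambda^{-p}$, the bound $\|b(s)\|\le\lambda$ implies*

*(i) $\|b\|\le R\lambda$ on $[s,s+\lambda^{-\delta}]$;*

*(ii) if $\delta=\delta_0$, then $\|b(t)\|\le\lambda/2$ for some $t\in[s,s+\lambda^{-\delta}]$.*

### 2.3 Ansatz

Fix $s$ and a large $\lambda$, and let $j_0$ be the largest integer with $2^{j_0}\le\lambda^{1/2}$. Set
$$X_j=\Delta_jX,\qquad H_j=\partial^{-1}X_j,\qquad\hat b=\mathbf 1_{t\ge s}\,b,\qquad A=\|\hat b\|_\infty.$$
Choose smooth even functions $P$ and $\chi\ge0$ as follows. The function $P$ equals $1$ on $\{\frac34\le|k|\le\frac83\}$ and is supported in $\{\frac7{10}\le|k|\le3\}$. The function $\chi$ is supported in $\{|k|\le\frac12\}$, and $\chi(0)=1$. Put $P_j=P(D/\mu)$, $\chi_j=\chi(D/\mu)$ and
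$$\mathcal A_j[f]\theta=2\Gamma(S_jf,\partial\theta)+\Gamma(\partial S_jf,\theta),\qquad\mathcal A_j=\mathcal A_j[\hat b],\qquad\gamma_j=\mu^{2/5}A.$$
For $j>j_0$, let $\theta_j$ solve the linear equation
$$(\mathcal L+\mu^2\chi_j+\gamma_j)\theta_j=\mathcal A_j\theta_j+\Delta_j\xi_\varepsilon,\qquad\theta_j(0)=H_j(0).\tag{2.4}$$
Thus $\theta_j=H_j$ up to time $s$. The operator $\mathcal A_j$ is skew-symmetric, which will allow us to bound $\theta_j$ however large $b$ is.

Let $z_j=\partial P_j\theta_j$ for $j>j_0$ and $z_j=0$ for $j\le j_0$. We define
$$g_j=z_j-X_j,\qquad g=\sum_jg_j,\qquad f=g+Z,\qquad r=b-f.$$
For fixed $\varepsilon$ these series converge rapidly, since $\theta_j$ depends linearly on the $j$th block of a smooth noise. Set
$$e_j[f]=P_j\mathcal A_j[f]\theta_j-2\Gamma(S_jf,z_j).$$
For $t\ge s$ we then have
$$\mathcal Lb=\partial\big(\Gamma(b,b)+2\Gamma(X+Y,b)+2\Gamma(X,Y)+\Gamma(Y,Y)\big),$$
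$$\mathcal Lg_j=\partial\big(2\Gamma(S_jb,z_j)+e_j[b]-\gamma_jP_j\theta_j\big)\qquad(j>j_0).$$
Substituting $b=r+f$ and writing $\xi^{\le}=\sum_{j\le j_0}\Delta_j\xi_\varepsilon$ gives $\mathcal Lr=\partial(\Gamma(r,r)+\Phi+F+\xi^{\le})$, where
$$\Phi=\sum_{j>j_0}\big(2\Gamma(r-S_jr,z_j)-e_j[r]+\gamma_jP_j\theta_j\big),$$
$$F=2\Gamma(r,Z)+2\Gamma(Y,b)+Q+\Gamma(f,f)-2\sum_j\Gamma(S_jf,g_j)+2X\prec f+2X\odot g-\sum_{j>j_0}e_j[f].$$
The flux $F$ is slightly too rough for an energy estimate, so we remove its contribution above a second frequency scale $\lambda$. Let
$$(\mathcal L+\lambda^2)\mathsf h=F,\quad\mathsf h(s)=0,\qquad y=\partial\mathsf h,\qquad v=r-y.$$
The remainder $v$ has mean zero and solves
$$\mathcal Lv=\partial\big(\Gamma(v,v)+\Psi+\xi^{\le}\big),\qquad\Psi=\Phi+\lambda^2\mathsf h+2\Gamma(r,y)-\Gamma(y,y).\tag{2.5}$$

## 3 Uniform in time bound

### 3.1 Stochastic objects

We write $\theta^\flat=\psi(D/\mu)\theta$, where $\psi\in C_c^\infty$ may change from line to line. Since $S_jf$ has frequencies at most $\mu$, we may replace $\theta$ by a suitable $\theta^\flat$ inside $(\mathcal A_j[f]\theta)^\flat$.

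**Lemma 3.1.** *Let $\kappa\in(0,1)$ and $p\ge1$. Outside an event of probability $C\lambda^{-p}$, for all $j>j_0$ and $t\le3$,*
$$\|\theta_j\|\lesssim(\lambda\mu)^\kappa\mu^{-1/2},\qquad\|\theta_j^\flat\|_\infty\lesssim(\lambda\mu)^\kappa\mu^{-1/2}\min\{1+\mu^{-1}\mathcal MA,\ \mu^{3/5}\}^{1/2}.$$

*Proof.* We use an energy estimate localised by a weight that spreads at the speed of the waves. Let $a=1+\kappa$ and $\ell_0=L/\mu$, and define
$$\dot\ell=C_1A-c_1(\mu^2+\gamma_j)(\ell-\ell_0),\qquad\ell(0)=\ell_0,$$
with constants $L,C_1,c_1$ to be chosen. Then $\ell\ge\ell_0$ and
$$\mu\ell\lesssim\min\{1+\mu^{-1}\mathcal MA,\ \mu^{3/5}\}.\tag{3.1}$$
Fix $x_0$, let $\phi=(\ell+\operatorname{dist}(x,x_0))^{-a}$, and apply Itô's formula to $\mathsf e=\int\phi|\theta|^2$ with $\theta=\theta_j$.

Since $\theta\cdot\mathcal A_j\theta=\partial(\theta\cdot\Gamma(S_j\hat b,\theta))$, the transport term contributes at most $CA\int|\partial\phi||\theta|^2$. On the other hand,
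$$\partial_t\phi=-\dot\ell\,|\partial\phi|\le-C_1A|\partial\phi|+2c_1(\mu^2+\gamma_j)\phi.$$
The transport term is therefore absorbed if $C_1$ is large.

Next, $\omega=\sqrt\phi$ satisfies $|\omega(x)/\omega(x')-1|\le|x-x'|/\ell_0$. It follows that
$$\langle\phi\theta,\partial^2\theta\rangle\le-\|\partial(\omega\theta)\|^2+\ell_0^{-2}\mathsf e,\qquad\|\omega\chi_j\omega^{-1}-\chi_j\|_{L^2\to L^2}\lesssim L^{-1}.$$
As $k^2+\mu^2\chi(k/\mu)\gtrsim\mu^2$, we get $\langle\phi\theta,(\partial^2-\mu^2\chi_j)\theta\rangle\le-c\mu^2\mathsf e$ for $L$ large. We choose $c_1$ small compared to $c$ and to $1$.

The Itô correction is $O(\mu\int\phi)=O(\mu^a)$. The martingale has quadratic variation of rate $O(\|\phi\theta\|^2)=O(\mu^a\mathsf e)$. Hence $N=\mu^{2-a}\mathsf e$ satisfies
$$dN\le\mu^2(C-cN)\,dt+dM,\qquad d\langle M\rangle\le C\mu^2N\,dt,$$
and $N(0)$ has bounded moments. Itô's formula for $N^q$ gives $\mathbf EN(t)^q\le C_q$. The Burkholder–Davis–Gundy inequality then gives $\mathbf E\sup_{t\le3}N^q\le C_q\mu^2$.

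Moving $x_0$ by $1/\mu$ changes $N$ by a bounded factor, so $\mathbf E\sup_{t,x_0}N^q\le C_q\mu^3$. Taking $q$ large, we find that $\sup N\le(\lambda\mu)^\kappa$ for all $j$, outside an event of probability $C\lambda^{-p}$. By Cauchy–Schwarz,
$$|\theta^\flat(x_0)|^2\lesssim\mu\,\ell^a\,\mathsf e=\mu^{-1}(\mu\ell)^aN,$$
and (3.1) yields the second bound. The first follows in the same way with $\phi=1$ and $N=\mu\|\theta\|^2$. ∎

We need one more object. For $|i-j|\le3$ and $\tau>0$, set
$$\mathcal K_{ij}(\tau)=\tilde\Delta_i\partial P_je^{\tau\partial^2},\qquad\Pi_{ij}(\tau,t)=\big(\mathcal K_{ij}(\tau)X_j(t-\tau)\big)\otimes X_i(t).$$

**Lemma 3.2.** *For small $\kappa>0$, the random variable $\sum_{i,j}\int_0^\infty\|\Pi_{ij}(\tau,\cdot)\|_{L^{48}([0,3];\mathcal C^{-\kappa})}\,d\tau$ has bounded moments of all orders.*

*Proof.* The covariance of the Fourier modes $\hat X(t-\tau,k)$ and $\hat X(t,k)$ is real, bounded and even in $k$. The symbol of $\mathcal K_{ij}$ is odd, so $\mathbf E\Pi_{ij}=0$.

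That symbol is bounded by $C\mu e^{-c\mu^2\tau}$. Wick's formula therefore gives
$$\mathbf E|\Delta_l\Pi_{ij}(\tau,t,x)|^2\lesssim2^l\mu^3e^{-2c\mu^2\tau},$$
and only $2^l\lesssim\mu$ contribute. By hypercontractivity and Bernstein's inequality, every $L^p(\Omega)$ norm of $\|\Pi_{ij}\|_{\mathcal C^{-\kappa}}$ is $O(\mu^{2-\kappa/2}e^{-c\mu^2\tau})$. It remains to integrate in $\tau$ and sum. ∎

### 3.2 Energy estimate

*Proof of Proposition 2.4.* We may assume that $\lambda$ is large. Fix $\kappa>0$, very small compared to $\delta$. We work on the event where $\|b(s)\|\le\lambda$, the bounds of Lemma 3.1 hold, and the random variables in Proposition 2.2(a) and Lemma 3.2 are at most $\lambda^\kappa$. Define
$$\mathsf N(t)=\|b\|_{L^\infty([s,t];L^2)}+\|b\|_{L^4([s,t];L^\infty)}+\|r\|_{L^2([s,t];H^{9/10})}.$$
This is continuous in $t$. Let $I=[s,s']$ be the largest subinterval of $[s,s+\lambda^{-\delta}]$ on which $\mathsf N\le R\lambda$. All functions of time below are restricted to $I$.

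Set $B_0=\lambda+A$, $B_{n+1}=B_n+\mathcal M(B_n^2)^{1/2}$ and $B=B_3$. The maximal inequality gives
$$\|B\|_{L^4(I)}\lesssim\lambda.$$
We write $\lesssim_*$ for a bound that holds up to a factor $C(\lambda\mu)^{C\kappa}$, where the constant in the exponent is absolute. After summing over $j$, we also allow a factor $B(t)^{C\kappa}$. This becomes $\lambda^{C\kappa}$ in $L^q(I)$ for the exponents $q<4$ used below.

**Step 1: the blocks $g_j$.** For $j>j_0$, the difference $\zeta_j=\theta_j-H_j$ vanishes at time $s$ and solves
$$(\mathcal L+\mu^2\chi_j)\zeta_j=(\mathcal A_j-\gamma_j)\theta_j.$$
Moreover $g_j=\partial P_j\zeta_j$. After applying $\psi(D/\mu)$, the semigroup in this equation has norm $O(e^{-c\mu^2t})$ on every $L^p$. Duhamel's formula and Lemma 3.1 give
$$\|\zeta_j^\flat\|_\infty\lesssim\mu^{-1}\mathcal M\big(A\|\theta_j^\flat\|_\infty\big)\lesssim_*\mu^{-3/2}B_2(1+B_2/\mu).$$
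We use this when $\mu\ge B_2$, and Lemma 3.1 directly when $\mu\le B_2$. This yields
$$\mu\|\zeta_j^\flat\|_\infty+\|g_j\|_\infty\lesssim_*\min\{B_2^{1/2},\,B_2\mu^{-1/2}\}.\tag{3.2}$$
The bound on $g_j$ also holds for $j\le j_0$, where $g_j=-X_j$. Consequently
$$\sum_j\|g_j\|_\infty+\|f\|_\infty\lesssim_*B^{1/2},\qquad\|\Delta_jf\|_\infty\lesssim_*B\mu^{-1/2}.\tag{3.3}$$

We also have $\|\theta_j^\flat\|_\infty\lesssim_*\mu^{-1/5}$ uniformly in time. Duhamel's formula in $L^2$ then gives, for $j>j_0$,
$$\|g_j\|\lesssim_*\mu^{-1/5}\big(\|b\|_{L^\infty L^2}+\mu^{-1/10}\|A\|_{L^4}\big)\lesssim\lambda\mu^{-1/5}.$$
Summing, and using (3.3) for the second norm,
$$\|f\|_{L^\infty L^2}+\|f\|_{L^4L^\infty}\lesssim_*\lambda^{9/10}.\tag{3.4}$$
Finally, $\|r\|_{\mathcal C^{1/10}}\lesssim\|r\|_\infty^{3/4}\|r\|_{H^{9/10}}^{1/4}$. Together with (3.3) and (3.4), this gives
$$\|r\|_{L^{16/5}\mathcal C^{1/10}}+\|b\|_{L^{16/5}\mathcal C^{1/10}}\lesssim_*\lambda.\tag{3.5}$$

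**Step 2: the flux $F$.** We claim that, for some absolute constant $C$,
$$\|F\|_{L^3\mathcal C^{-C\kappa}}\lesssim_*\lambda.\tag{3.6}$$
The terms $\Gamma(r,Z)$, $\Gamma(Y,b)$ and $Q$ are covered by (3.5) and the product estimate. By (3.3), the terms $\Gamma(f,f)$ and $\sum_j\Gamma(S_jf,g_j)$ are $\lesssim_*B$ in $L^\infty$, and so is each dyadic piece of $X\prec f$.

The term $e_j[f]$ has frequencies of order $\mu$. By (2.3),
$$\|e_j[f]\|_{L^p}\lesssim\|\partial S_jf\|_{L^p}\|\theta_j^\flat\|_\infty,\tag{3.7}$$
and the same holds with $r$ in place of $f$. Hence
$$\|e_j[f]\|_\infty\lesssim_*\min\{\mu B^{1/2},\mu^{1/2}B\}\,\mu^{-1/2}(1+B/\mu)^{1/2}\lesssim B.$$

It remains to treat $X\odot g$. The blocks $j\le j_0$ contribute $\lesssim_*\lambda^{1/2}$. For $j>j_0$, write $g_j=g_j'+g_j''$, where these correspond to the sources $\mathcal A_jH_j$ and $\mathcal A_j\zeta_j-\gamma_j\theta_j$ in Duhamel's formula.

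We have $\|g_j'\|_\infty\lesssim_*B\mu^{-1/2}$, so the same bound holds for $g''_j$ by (3.2). For $\mu\ge B$, inserting (3.2) into Duhamel's formula gives the better bound
$$\|g_j''\|_\infty\lesssim_*B^2\mu^{-3/2}+B\mu^{-11/10}.$$
Therefore $\sum_j\|X\odot g_j''\|_\infty\lesssim_*B$.

For $g'_j$, the kernel of $\mathcal K_{ij}(\tau)$ satisfies $\int|K|(1+\mu|x|)\lesssim\mu e^{-c\mu^2\tau}$. By (2.3), and with all functions evaluated at time $t-\tau$,
$$\big\|\mathcal K_{ij}\mathcal A_jH_j-2\Gamma(S_jb,\mathcal K_{ij}X_j)\big\|_\infty\lesssim_*e^{-c\mu^2\tau}\mu^{7/5}\|b\|_{\mathcal C^{1/10}}.$$
After integrating in $\tau$ and multiplying by $X_i$, this error is $\lesssim_*\mu^{-1/10}\lambda$ in $L^3L^\infty$, which is summable. What is left is a linear combination of components of
$$\sum_{i,j}\int_0^{t-s}S_jb(t-\tau)\otimes\Pi_{ij}(\tau,t)\,d\tau.$$
Since $\frac13=\frac5{16}+\frac1{48}$, this is bounded by (3.5) and Lemma 3.2. The claim (3.6) follows.

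**Step 3: the flux $\Psi$.** The smoothing estimates for $e^{t(\partial^2-\lambda^2)}$, Young's inequality in time and (3.6) give
$$\lambda\|\mathsf h\|_{L^3L^\infty}+\|y\|_{L^3L^\infty}\lesssim_*1,\qquad\|y\|_{L^\infty L^\infty}\lesssim_*\lambda^{2/3},\qquad\|y\|_{L^2H^{9/10}}\lesssim_*\lambda^{9/10}.\tag{3.8}$$
By (3.7) and Lemma 3.1,
$$\|\Phi\|\lesssim_*\sum_{j>j_0}\mu^{-1/10}\big(\|r\|_{H^{9/10}}+A\big),$$
so that $\|\Phi\|_{L^2L^2}\lesssim_*\lambda^{19/20}$. Using $\|r\|_{L^\infty L^2}\lesssim\lambda$ and $|I|\le\lambda^{-\delta}$, we conclude that
$$\|\Psi\|_{L^2L^2}\lesssim_*\lambda^{19/20}+\lambda^{1-\delta/6}.$$
This is $o(\lambda)$ for $\kappa$ small enough.

**Step 4: Itô's formula.** By (2.5) and Lemma 2.1,
$$d\|v\|^2+\|\partial v\|^2dt\le\|\Psi\|^2dt+C\lambda^{3/2}dt+dM,\qquad d\langle M\rangle\le C\|\partial v\|^2dt.$$
By the exponential martingale inequality, $M_t-\frac12\int_s^t\|\partial v\|^2\le\lambda$ for all $t$, outside an event of probability $e^{-c\lambda}$. Since $\|v(s)\|\le\lambda+o(\lambda)$ by (3.4), we obtain
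$$\|v(t)\|^2+\tfrac12\int_s^t\|\partial v\|^2\le2\lambda^2\qquad(t\in I).\tag{3.9}$$
Now $\|v\|_\infty^2\lesssim\|v\|\|\partial v\|$. With (3.4) and (3.8), this shows that $\mathsf N(s')\le C_0\lambda+o(\lambda)$ for an absolute constant $C_0$. Taking $R=C_0+1$ forces $I=[s,s+\lambda^{-\delta}]$, which proves (i).

**Step 5: decay.** Let $X^\le=\sum_{j\le j_0}X_j$, so that $\|X^\le\|_\infty\lesssim_*\lambda^{1/4}$ and $\|\partial X^\le\|\lesssim_*\lambda^{3/4}$. The function $\tilde v=v-X^\le$ solves $\partial_t\tilde v=\partial(\Gamma(\tilde v,\tilde v)+G)$ with
$$G=\partial\tilde v+\Psi+2\Gamma(\tilde v,X^\le)+\Gamma(X^\le,X^\le).$$
By (3.9), $\|\partial\tilde v\|_{L^2L^2}\le3\lambda$ and $\|G\|_{L^2L^2}\lesssim_*\lambda^{5/4}$. If $\delta=\delta_0$, Proposition 2.3 provides $t\in I$ with $\|\tilde v(t)\|\le\lambda/4$. Since $\|b-\tilde v\|=o(\lambda)$ on $I$, (ii) follows. ∎

### 3.3 Stopping times and iteration

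*Proof of Theorem 1.2.* Let $\Lambda$ be a large power of $2$, let $\tau=\frac12\Lambda^{-\delta_0/2}$, and let $t\in[2\tau,1]$. For dyadic $\lambda\ge\Lambda$, define
$$s_\lambda=\inf\{t'\ge t-\tau:\|b(t')\|\le\lambda\}\wedge2.$$
We apply Proposition 2.4(ii) at each $s_\lambda$ with $\lambda>\Lambda$, and Proposition 2.4(i) at $s_\Lambda$ with $\delta=\delta_0/2$. The exceptional events have total probability at most $C_p\Lambda^{-p}$, and we work outside them.

Since $b(t-\tau)\in L^2$, we have $s_\lambda=t-\tau$ for all large $\lambda$. Descending induction gives $s_{\lambda/2}\le s_\lambda+\lambda^{-\delta_0}$ for every $\lambda>\Lambda$. Hence
$$s_\Lambda\le t-\tau+C\Lambda^{-\delta_0}\le t,$$
and (i) shows that $\|b\|\le R\Lambda$ on $[t,t+\tau]$.

The initial condition is arbitrary and $X,Y,Z$ are stationary, so the same conclusion holds for every $t\ge2\tau$. Covering $[t,t+1]$ by $O(1/\tau)$ such intervals, we get for every $p$
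$$\mathbf P\Big(\sup_{[t,t+1]}\|b\|>R\Lambda\Big)\le C_p\Lambda^{-p}\qquad\text{whenever }\Lambda\ge C(1\wedge t)^{-2/\delta_0}.$$
Since $L^2\subset\mathcal C^{-3/4}$, Proposition 2.2(a) now gives (1.2) for solutions to (2.2), uniformly in $\varepsilon$, with $N=2/\delta_0$. By Proposition 2.2(b), the limiting solution cannot explode and obeys the same bound. ∎

## 4 Dissipation bounds

In this section we prove Proposition 2.3. The argument is deterministic, and the notation is independent of that of Sections 2.3 and 3.

### 4.1 Entropies

Let $J(u)=2\Gamma(u,\cdot)$, with eigenvalues $c_-\le c_+$ and unit eigenvectors $r_\pm$. Setting $m=\alpha-1-\beta^2$ and $y=u_2+\beta u_1$, we have
$$J=2u_1\,\mathrm{Id}+2\begin{pmatrix}mu_1+\beta y&y\\y&0\end{pmatrix}.\tag{4.1}$$
An *entropy pair* consists of locally Lipschitz functions $(\eta,q)$ with $\nabla q=J\nabla\eta$. If $(\eta,q)$ is one, so is its *reflection* $(\eta(-u),-q(-u))$. Reflection exchanges the two characteristic families.

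We assume $m\neq0$ in this subsection. Then $c_+-c_-\gtrsim|u|$. Use polar coordinates $(\rho,\varphi)$, write $c_\pm=\rho\,l_\pm(\varphi)$, and let $\omega(\varphi)$ be the angle from $u$ to $r_+$. These functions of $\varphi$ are analytic.

On a connected component $S$ of $\{u\cdot r_+\ne0\}$, orient $r_+$ so that $|\omega|<\pi/2$, and set
$$w=\rho\exp\int\tan\omega\,d\varphi.$$
Then $\nabla w$ is parallel to $r_+$, so $w$ is a Riemann invariant. We call $S$ a *sector* if $w/\rho\to0$ at both of its edges. In that case we normalise $w$ so that $w\le\rho$, and extend it by zero.

**Lemma 4.1.** *Let $S$ be a sector. For $\operatorname{Re}k$ large there are entropy pairs $(\eta_k,q_k)$, homogeneous of degrees $k$ and $k+1$ and vanishing outside $S$. They are holomorphic in $k$, real for real $k$, and satisfy $|\nabla\eta_k|\lesssim|k|\rho^{\operatorname{Re}k-1}$. In $S$,*
$$\eta_k=w^ka_k,\qquad q_k=\frac{kc_++\rho\,n_k}{k+1}\,\eta_k,\qquad|n_k|\lesssim|\sin\omega|,\tag{4.2}$$
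*and, for some function $a_\infty>0$ independent of $k$,*
$$|\log a_k|+\operatorname{Re}k\,|\log(a_k/a_\infty)|\lesssim1+\log(\rho/w).\tag{4.3}$$

*Proof.* Write $\mathsf s=\sin\omega$, $\mathsf c=\cos\omega$ and $d=l_+-l_-$. Inserting (4.2) into the equations $r_\pm\cdot\nabla q=c_\pm\,r_\pm\cdot\nabla\eta$ shows that they are equivalent to
$$(\log a)'=\frac n{d\,\mathsf{sc}},\qquad\mathsf{sc}\,n'=-k(n-n_\infty)-n\Big(\mathsf c^2+\frac{n-l_+}d\Big),$$
where $n_\infty=\mathsf s(l_+\mathsf s-l_+'\mathsf c)$.

On each of the finitely many components of $\{\mathsf s\ne0\}$, we integrate in the direction in which $\operatorname{sgn}(\mathsf s)\varphi$ increases. As long as $\nu=|n-n_\infty|\le|\mathsf s|$, the derivative in this direction satisfies
$$|\mathsf{sc}|\,\dot\nu\le-\nu\operatorname{Re}k+C|\mathsf s|.$$
Thus the region $\nu\le(2C+1)|\mathsf s|/\operatorname{Re}k$ is invariant when $\operatorname{Re}k$ is large. Start from $n=n_\infty$ at points tending to the initial endpoint, and pass to a limit by the theorems of Arzelà–Ascoli and Montel. This gives a solution $n_k$ in that region which is holomorphic in $k$.

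Define $a_k$ and $a_\infty$ by integrating the first equation from a fixed angle, with $n=n_k$ and $n=n_\infty$ respectively. Near each edge $\tan\omega$ has a constant sign, so $\int\mathsf c^{-1}d\varphi\lesssim1+\log(\rho/w)$. This gives (4.3).

Finally, $\mathsf c$ vanishes to finite order at the edges, so $w/\rho\lesssim\mathsf c^{\,\epsilon}$ for some $\epsilon>0$. The gradient bound follows for $\operatorname{Re}k$ large. ∎

The geometry of the sectors depends on the sign of $m$.

**Lemma 4.2.** *(a) If $m<0$, there are three sectors $S_1,S_2,S_3$, whose closures cover the plane. Each has opening less than $\pi$, and the ray separating two of them lies in the reflection of the third. In each sector $w/\rho\gtrsim(\cos\omega)^C$, and exactly one ray has $\omega=0$.*

*(b) If $m>0$, there is a sector $S$ of opening greater than $\pi$ with the following properties. Set $w_\pm(u)=w(\pm u)$. Then $\{w_+=w_-\}$ is a line, $\{w_+>w_-\}$ is a half-plane, and*
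$$r_+\cdot\nabla c_+\ne0\quad\text{on }\{w_+\ge w_-\}\setminus\{0\}.\tag{4.4}$$

*Proof.* By (4.1), the argument of $r_+$ is half that of $mu_1+\beta y+2iy$. If $m<0$, it decreases by $\pi$ over a full turn. Then $\omega'\le-1$, and $\omega$ decreases by $3\pi$ in total, which gives (a).

Let $m>0$. Away from the ray $\mathcal R=\{y=0,\ u_1<0\}$, write
$$(u_1,y)=t\,(1-\beta\tau-\tau^2,\ m\tau),\qquad t>0,\quad\tau\in\mathbf R.$$
Then $r_+$ is parallel to $(1,\tau)$, while on $\mathcal R$ it is parallel to $(0,1)$. We have $u\cdot(1,\tau)=t\,p(\tau)$, where
$$p(\tau)=(1-\beta\tau)(1-\beta\tau-\tau^2)+m\tau^2.$$
Let $S$ be the component of $\{u\cdot r_+\neq0\}$ containing $\tau=0$. Since $p>0$ when $u_1\ge0$, it contains a closed half-plane with the origin removed. Integrating $du\cdot(1,\tau)=0$ shows that the level curve of $w$ through $(u_1,y)=(1,0)$ is
$$t=p(\tau)^{-1/2}\exp\int_0^\tau\frac{\tau'(1-\beta\tau'/2)}{p(\tau')}\,d\tau'.\tag{4.5}$$
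Any positive zero of $p$ satisfies $\beta\tau<1$. Hence $t\to\infty$ at the zeros of $p$ adjacent to $0$. There are three cases.

- If $p$ has zeros of both signs, then $S$ is a sector that does not meet $\mathcal R$.
- If $p$ has no real zero, then $\beta=0$ and $t\tau^2\to\infty$ as $|\tau|\to\infty$. So $S$ is a sector, equal to the complement of $\overline{\mathcal R}$.
- Otherwise $\beta>0$ and $p$ has no positive zero. Since $p'(0)<0$, its roots are not all negative, so it has exactly one real zero, which is simple. Level curves escape to infinity on both sides of the corresponding ray, and $S$ is again a sector.

In the last case, for $\tau>0$,
$$\frac{\tau(1-\beta\tau/2)}{p}+\frac1{2(\tau+\beta)}=\frac{1+(1+m)\tau^2}{2p\,(\tau+\beta)}>0.$$
Since $p\sim\beta\tau^3$, (4.5) gives $\lim_{\tau\to\infty}t\tau^2>1$. The level curve through $(1,0)$ therefore meets $\mathcal R$ beyond $(-1,0)$.

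In all three cases $w_+<w_-$ on $\mathcal R$. Now $r_+\cdot\nabla c_+=6\,\mathsf C(r_+)$, and $\mathsf C(1,\tau)=\alpha/3+\beta\tau+\tau^2>0$ because $\alpha>\beta^2$. This proves (4.4).

Finally, on each of the two components of $S\cap(-S)$ we have $\partial_\varphi\log(w_+/w_-)=\tan\omega+\cot\omega\neq0$. The ratio $w_+/w_-$ thus runs monotonically between $0$ and $\infty$ there, which gives the remaining claims. ∎

When $m>0$, we set $W=w_+\vee w_-$. This function is Lipschitz and comparable to $|u|$.

**Lemma 4.3.** *If $m>0$, there is an entropy pair with polynomially growing gradient whose entropy satisfies $E\asymp W^{k_1}(\log_+W)^2$ for some $k_1$.*

*Proof.* For $k_2>k_1$, with $k_1$ large, set
$$E_+=\operatorname{Re}\frac1{\pi i}\int_{\operatorname{Re}k=k_2}\frac{\eta_k}{(k-k_1)^3}\,dk,$$
and define its flux by the same formula. The integral does not depend on $k_2$. Letting $k_2\to\infty$ shows that it vanishes for $w_+\le1$.

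For $w_+>1$, take $k_2=k_1+1/\log w_+$. Replacing $a_k$ by $a_\infty$ gives exactly $a_\infty w_+^{k_1}(\log w_+)^2$. By (4.3), the relative error is $O(1/k_1)$ on $\{w_+\ge w_-/2\}$.

Elsewhere, (4.3) gives
$$|E_+|\lesssim(\rho/w_+)^Cw_+^{k_1}(\log_+w_+)^2\lesssim2^{-k_1}W^{k_1}(\log_+W)^2.$$
For $k_1$ large, $E(u)=E_+(u)+E_+(-u)$ is therefore as required. ∎

### 4.2 The commutation relation

Suppose that Proposition 2.3 fails. Then there is a sequence of counterexamples on intervals of length $\lambda^{-\delta}$, with $\lambda\to\infty$ and $\delta\to0$. Along this sequence, we call a quantity

- *moderate* if its absolute value is at most $\lambda^{o(1)}$;
- *negligible* if it is $O(\lambda^{-c})$ for some $c>0$;
- *substantial* if its absolute value is at least $\lambda^{-o(1)}$.

After passing to a subsequence, any given quantity is either negligible or substantial.

Fix $k_*\ge200$, large compared to all the degrees and exponents used in Section 4.3, and set $T=\lambda^{1/(8k_*)}$. The function $V(t,x)=\lambda^{-1}v(t/\lambda,-x)$ solves
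$$\partial_tV+\partial\Gamma(V,V)=\partial\tilde G,\qquad\|V\|\ge\tfrac14,$$
on an interval of length $\lambda^{1-\delta}$. There, the time averages of $\|\partial V\|^2$ and $\lambda\|\tilde G\|^2$ are at most $9\lambda^\delta$. By the pigeonhole principle and a time shift, we may assume that their averages over $[0,T]$ are moderate, and that $\|\partial V(0)\|$ is moderate.

Let $U$ be the mollification of $V$ at scale $h=\lambda^{-1/4}$ by a Schwartz kernel $\varrho_h$ with compactly supported Fourier transform. Then $\partial_tU+J(U)\partial U=\mathsf f$, where
$$\mathsf f(x)=\partial\varrho_h*\tilde G(x)+2\int\varrho_h(x')\,\Gamma\big(U(x)-V(x-x'),\,\partial V(x-x')\big)\,dx'.$$
It follows that $\|\mathsf f\|_{L^1}\lesssim h^{-1}\|\tilde G\|+h\|\partial V\|^2$, and so
$$\|\mathsf f\|_{L^1([0,T]\times\mathbf T)}\le Th\lambda^{o(1)}.\tag{4.6}$$
For an entropy pair, $|\partial_t\eta(U)+\partial q(U)|$ is bounded by $|\mathsf f|$ times the local Lipschitz constant of $\eta$ at $U$. This follows from the chain rule after mollifying $\eta$ and $q$.

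There is an entropy $\eta\asymp|u|^{k_*}$ with $|\nabla\eta|\lesssim|u|^{k_*-1}$. If $m\ne0$, take the sum of $\eta_{k_*}$ and its reflection over the sectors of Lemma 4.2. If $m=0$, the matrices (4.1) commute. In suitable orthonormal coordinates we then have $\Gamma(u,u)=(\kappa_1u_1^2,\kappa_2u_2^2)$, with $\kappa_i\ne0$ by (H2), and we take $|u_1|^{k_*}+|u_2|^{k_*}$.

By Bernstein's inequality, $\mathsf y=\int\eta(U)$ satisfies $|\dot{\mathsf y}|\lesssim(\mathsf y/h)^{1-1/k_*}\|\mathsf f\|_{L^1}$. By (4.6), $\mathsf y^{1/k_*}$ varies by a negligible amount on $[0,T]$. Hence
$$\sup_{t\le T}\|U\|_{L^{k_*}}\le\lambda^{o(1)},\qquad\sup_{t\le T}\|U\|_\infty\le\lambda^{1/(4k_*)+o(1)}.\tag{4.7}$$
In particular, every entropy pair with $|\nabla\eta|\lesssim(1+|u|)^{k_*/4}$ satisfies
$$\|\partial_t\eta(U)+\partial q(U)\|_{L^1([0,T]\times\mathbf T)}\le\lambda^{-1/6}.\tag{4.8}$$

Write $\langle\phi\rangle$ for the average of $\phi(U)$ over $[0,T]\times\mathbf T$. Then $\langle u\rangle=0$ and $\langle|u|^2\rangle\gtrsim1$. By (4.7), $\langle|u|\rangle$ is substantial. For pairs $(\eta_i,q_i)$ we set
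$$[i,j]=\langle\eta_iq_j-\eta_jq_i\rangle.$$

**Lemma 4.4.** *Consider pairs with $|\eta_i|+|q_i|\lesssim(1+|u|)^{k_*}$ such that $e_i=\partial_t\eta_i(U)+\partial q_i(U)$ has norm at most $\lambda^{o(1)}/T$ in $L^1([0,T]\times\mathbf T)$. Then*
$$[1,2]=\langle\eta_1\rangle\langle q_2\rangle-\langle\eta_2\rangle\langle q_1\rangle+O(\lambda^{o(1)}/T),\tag{4.9}$$
$$[1,2][3,4]-[1,3][2,4]+[1,4][2,3]=O(\lambda^{o(1)}/T).\tag{4.10}$$

*Proof.* Let bars denote spatial means, and let $\Theta$ be the mean zero primitive of $\eta_1-\bar\eta_1$. Then
$$\frac d{dt}\int\Theta\,\eta_2=\int(\eta_1q_2-\eta_2q_1)-\bar\eta_1\bar q_2+\bar\eta_2\bar q_1+O\big(\|e_1\|_{L^1}\|\eta_2\|_{L^1}+\|e_2\|_{L^1}\|\eta_1\|_{L^1}\big).$$
Average over $[0,T]$. The boundary terms are moderate by (4.7), and $\bar\eta_i$ varies by at most $\lambda^{o(1)}/T$. This proves (4.9). The Plücker identity for the four plane vectors $(\langle\eta_i\rangle,\langle q_i\rangle)$ then gives (4.10). ∎

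### 4.3 Proof of Proposition 2.3

We derive a contradiction for each sign of $m$.

**The case $m=0$.** Some component, say $u_1$, has $\langle|u_1|\rangle$ substantial. Since $\langle u_1\rangle=0$, the same is true of its positive and negative parts.

Consider the four pairs $\eta=(\pm u_1)_+^k$, $q=\frac{2k}{k+1}\kappa_1u_1\eta$, with $k=2,3$. Brackets between opposite signs vanish. The two other brackets are non-zero multiples of $\langle(\pm u_1)_+^6\rangle$, hence substantial. This contradicts (4.10).

**The case $m<0$.** Fix a large real $k$. Let $(\eta_i^+,q_i^+)$ be the pair of degree $k$ associated with $S_i$, and let $(\eta_i^-,q_i^-)$ be its reflection. By (4.2), for $k$ large,
$$\eta_j^-q_i^+-\eta_i^+q_j^-\gtrsim|u|\,\eta_i^+\eta_j^-.\tag{4.11}$$
These entropies vanish to finite order at the edges of their supports. We shall use without further mention the following consequence of (4.7) and Hölder's inequality: if $0\le\phi\lesssim(1+|u|)^N\psi^{1/N}$ and $\langle\psi\rangle$ is negligible, then so is $\langle\phi\rangle$.

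Let $I_\pm$ be the set of $i$ for which $\langle\eta_i^\pm\rangle$ is substantial. We claim that
$$\text{there is no }i\text{ with }I_\pm\subset\{i\}\text{ and }i\notin I_\mp.\tag{4.12}$$
Indeed, by Lemma 4.2(a) the average of $\operatorname{dist}(u,\pm S_i)$ would otherwise be negligible. Some linear form dominates $|u|$ on $\pm S_i$, so this is incompatible with $\langle u\rangle=0$ and $\langle|u|\rangle$ being substantial.

Suppose first that some $\langle\eta_i^+\eta_j^-\rangle$ is substantial, so that $i\in I_+$ and $j\in I_-$. For $l\in I_\pm$, define the mean speed $\bar c_l^\pm=\langle q_l^\pm\rangle/\langle\eta_l^\pm\rangle$. By (4.9) and (4.11), $\bar c_i^+-\bar c_j^-$ is substantial.

On the other hand, (4.9) shows that pairs with disjoint supports have the same mean speed, up to a negligible error. If $l\in I_+\cap I_-$, this gives
$$\bar c_i^+\approx\bar c_l^+\approx\bar c_l^-\approx\bar c_j^-,$$
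a contradiction. So $I_+$ and $I_-$ are disjoint non-empty subsets of $\{1,2,3\}$. One of them is a singleton, which contradicts (4.12).

Suppose now that all the $\langle\eta_i^+\eta_j^-\rangle$ are negligible. Then the average distance from $u$ to the six edges of the sectors $\pm S_i$ is negligible. Each $\eta_i^\pm$ is positive on exactly one of these six rays, and different entropies correspond to different rays. On its ray, the relevant eigenvector is radial, and its eigenvalue is non-zero by (H2).

By (4.12), at least two of the six entropies have substantial averages. For each of these two, take the pairs of degrees $k$ and $k+1$. By (4.2), on the corresponding ray,
$$\eta_kq_{k+1}-\eta_{k+1}q_k=\Big(\frac{k+1}{k+2}-\frac k{k+1}\Big)c_\pm\,\eta_k\eta_{k+1},$$
and the left hand side vanishes on the other five rays. Both of these brackets are therefore substantial. The four mixed brackets involve functions that vanish on all six rays, so they are negligible. This contradicts (4.10).

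**The case $m>0$.** The number $M=\max_xW(U(0,x))$ is moderate and bounded below. Replacing $U$ by $M^{-1}U(\cdot/M,\cdot)$ changes all our estimates only by moderate factors, so we may assume that $M=1$. Fix a small $\iota>0$.

*Step 1: confinement.* The entropy $E$ of Lemma 4.3 vanishes at time $0$. By (4.8), at all times,
$$|\{x:W(U)>1+\iota/2\}|\le\lambda^{-1/6+o(1)}.\tag{4.13}$$
The entropy $E(\cdot/(1-\iota))$ has substantial integral at time $0$, because $\|\partial U(0)\|$ is moderate. By (4.8), its integral stays positive. Hence the loop $U(t,\cdot)$ always meets $\{W>1-\iota\}$.

Call $t$ *good* if $\|\partial U(t)\|^2$ is at most twice its time average. At least half of all times are good. At a good time, $U$ has a moderate $\frac12$-Hölder norm, so (4.13) forces $W(U)\le1+\iota$ everywhere.

*Step 2: crossing.* We claim that, at each good time, $w_+(U)$ or $w_-(U)$ takes all values in $[1-2\iota,1-\iota]$ or all values in $[1-3\iota,1-2\iota]$.

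Suppose not, and say that $w_+(U)>1-\iota$ somewhere. Then $w_+(U)>1-2\iota$ everywhere. A mean zero loop cannot lie in the half-plane $\{w_+>w_-\}$, so $w_-(U)>1-2\iota$ somewhere. Thus $w_-(U)>1-3\iota$ everywhere.

By Lemma 4.2(b), the loop then lies in the union of two small balls centred at the two points where $w_+=w_-=1$. Being connected, it lies in one of them, which contradicts its having mean zero.

By symmetry, we may therefore assume that, for a fixed fraction of good times, $w_+(U)$ takes all values in a fixed interval $I_0\subset[1-3\iota,1-\iota]$. For every non-zero $\phi\in C_c^\infty(I_0)$, the Hölder bound shows that
$$\big\langle\phi(w_+)^2\,\mathbf 1_{W\le1+\iota}\big\rangle\ \text{ is substantial.}\tag{4.14}$$

*Step 3: oscillatory entropies.* We use Lax's expansion [Lax71]. In $S$, let $D_\pm$ be derivatives in the directions $r_\pm$, normalised so that $D_+w_+=1$. Note that $D_-w_+=0$. Set $d_0=0$ and define recursively
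$$(c_+-c_-)D_-a_n+a_nD_-c_++D_-d_n=0,\qquad d_{n+1}=-a_nD_+c_+-D_+d_n.$$
The first equation is an ODE along the level curves of $w_+$. On a fixed ray of $S$ we prescribe $a_0=\phi(w_+)$, and $a_n=0$ for $n\ge1$. All coefficients are then supported in $\{w_+\in\operatorname{supp}\phi\}$, and $a_0$ equals $\phi(w_+)$ times a positive function.

Let $\Omega=T^{1/3}$. Let $\psi$ be a smooth cutoff equal to $1$ on $[0,1+\iota]$ and to $0$ beyond $1+2\iota$. Put
$$\eta=\psi(W)\,e^{i\Omega w_+}\sum_{n=0}^6\frac{a_n}{(i\Omega)^n},\qquad q=c_+\eta+\psi(W)\,e^{i\Omega w_+}\sum_{n=1}^6\frac{d_n}{(i\Omega)^n}.$$
By construction, $|\nabla q-J\nabla\eta|\lesssim\Omega^{-6}+\mathbf 1_{W>1+\iota}$ and $|\nabla\eta|\lesssim\Omega$. By (4.6) and (4.13), the $L^1$ norm of $\partial_t\eta(U)+\partial q(U)$ is at most
$$\lambda^{o(1)}\,T\big(\Omega^{-6}+\lambda^{-1/12}+\Omega\lambda^{-1/4}\big)\le\lambda^{o(1)}/T.$$
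Lemma 4.4 thus applies to the real and imaginary parts of $(\eta,q)$. Their bracket is
$$\langle\operatorname{Im}(\bar\eta q)\rangle=\Omega^{-1}\big\langle\psi(W)^2a_0^2\,D_+c_+\big\rangle+O(\Omega^{-2}).$$
For $\iota$ small, (4.4) shows that $D_+c_+$ has a fixed sign and is bounded away from zero on the support of $\psi(W)a_0$. By (4.14), the bracket has absolute value at least $\lambda^{-o(1)}\Omega^{-1}$.

Carry out this construction for two functions $\phi$ with disjoint supports. The mixed brackets vanish, so (4.10) gives
$$\lambda^{-o(1)}\Omega^{-2}\le\lambda^{o(1)}\Omega^{-3}.$$
This is impossible, and the proof is complete. ∎

## 5 Exponential mixing

Because the nonlinearity is quadratic, any two solutions can be joined by a shift of the noise with finite energy. This is a coupling by change of measure in the spirit of [ATW06].

**Proposition 5.1.** *There is $c>0$ such that $\|\mathcal P_2(x,\cdot)-\mathcal P_2(y,\cdot)\|_{TV}\le1-c$ for all $x,y\in\mathcal X$.*

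*Proof.* Let $u_\varepsilon^x$ and $u_\varepsilon^y$ solve (2.2) with the same noise, and set $d_\varepsilon=u_\varepsilon^y-u_\varepsilon^x$. Combine the regularised version of (1.2) with Proposition 2.2(c), restarted shortly before each time in $[1,2]$. This shows that $\sup_{[1,2]}\|d_\varepsilon\|_{\mathcal C^{1/3}}$ has all moments bounded uniformly in $x,y,\varepsilon$. By interpolation, $d_\varepsilon$ converges in probability in $C([1,2];L^\infty)$.

Let $\chi:[0,2]\to[0,1]$ be smooth, with $\chi=0$ on $[0,1]$ and $\chi(2)=1$. A direct computation shows that $\tilde u_\varepsilon=u^x_\varepsilon+\chi d_\varepsilon$ solves (2.2) with the additional forcing $\partial k_\varepsilon$, where
$$k_\varepsilon=\chi(1-\chi)\,\Gamma(d_\varepsilon,d_\varepsilon)+\chi'\,\partial^{-1}d_\varepsilon.$$
The $k_\varepsilon$ converge in $C([0,2];L^\infty)$ to an adapted process $k$, and $\mathbf E\int_0^2\|\sigma^{-1}k\|^2\le K$ with $K$ independent of $x$ and $y$. The $\tilde u_\varepsilon$ converge on all of $[0,2]$. By Proposition 2.2(b), $\mathcal S(x,\mathbf X,k)$ therefore exists on $[0,2]$ and equals $u^y(2)$ at time $2$.

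Now let $\hat u_\varepsilon=\mathcal S(x,\mathbf X_\varepsilon,\varrho_\varepsilon*k)$. It has the same limit as $\tilde u_\varepsilon$, and it solves (2.2) with $\xi$ replaced by $\xi+\sigma^{-1}k$. By Girsanov's theorem, the law of this shifted noise has relative entropy at most $K/2$ with respect to that of $\xi$. The same bound holds for the law of $\hat u_\varepsilon(2)$ with respect to that of $u^x_\varepsilon(2)$. By lower semicontinuity,
$$H\big(\mathcal P_2(y,\cdot)\,\big|\,\mathcal P_2(x,\cdot)\big)\le K/2.$$
The Bretagnolle–Huber inequality $\|\cdot\|_{TV}\le1-\frac12e^{-H}$ concludes the proof. ∎

*Proof of Theorem 1.3.* By Proposition 5.1, $\mathcal P_2$ is a strict contraction in total variation on the probability measures on $\mathcal X$. It has a unique fixed point $\mu_\star$, which is invariant for every $\mathcal P_t$ since these operators commute. Iterating the contraction gives the exponential convergence. Integrating (1.2) against $\mu_\star$ gives the moment bounds. ∎
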